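# Near-Linear-Space Exact Distance Oracles for Bounded-Genus and Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A distance oracle stores a graph so that the distance between two given nodes can be reported quickly. For undirected graphs that exclude a fixed minor, near-linear space and polylogarithmic query time have long been available, provided that an error factor $1+\epsilon$ is tolerated.

We show that the error can be removed and that the graph may be directed. There is an absolute constant $c$ such that, for every fixed graph $H$, every $n$-node $H$-minor-free digraph with real arc lengths has an *exact* distance oracle with space $O(n\log^c n)$ and query time $O(\log^c n)$. The best published space bound for polylogarithmic query time was $O(n^{2-1/(4h-1)})$, for $H=K_h$. For digraphs of Euler genus $g$, our bounds depend polynomially on $g$. Preprocessing takes expected polynomial time.

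## 1 Introduction

An *exact distance oracle* for a digraph is a data structure that, given nodes $u$ and $v$, returns the length $d(u,v)$ of a shortest $u$-to-$v$ path. It is judged by its space, its query time, and its preprocessing time. One would like the space to be about the size of the graph and the query time to be negligible.

*Restricted graph families.* Kawarabayashi, Klein, and Sommer [KKS11], building on [Tho04, AG06], reached this goal for approximate distances. They gave $(1+\epsilon)$-approximate oracles with linear space and query time $O(\epsilon^{-2}\log^2 n)$ for undirected planar, bounded-genus, and minor-free graphs.

*Exact distances.* Exact answers have been much more expensive. For planar digraphs, the published oracles lose a factor $n^{o(1)}$ in either space or query time [CGL+23]. For minor-free graphs, the published oracles with polylogarithmic query time use space whose exponent tends to 2 as the excluded minor grows [LW24, KZ25].

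### Our contribution

We prove that in every proper minor-closed family, exact directed distances cost only polylogarithmic factors more than approximate undirected ones.

| Digraphs | Space | Query time | |
|---|---|---|---|
| Euler genus $g\ge1$ | $n(g\log n)^{O(1)}$ | $(g\log n)^{O(1)}$ | Theorem 1 |
| $H$-minor-free | $O_H(n\log^c n)$ | $O_H(\log^c n)$ | Theorem 2 |

*Table 1. Our exact oracles. The exponents are absolute constants.*

We have not optimized the exponents, and they are large. Unlike in [KKS11], the space is not strictly linear.

There are three ingredients.

1. A binary search finds where a shortest path meets a separator. The search may have to follow both halves of an interval. We show that it never has to do so for two intervals at once (Section 4).
2. A directed shortest path can cross a separator many times. A version of the search with two separators handles this (Sections 4 and 5).
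3. Inside a vortex, paths can cross without meeting. We show that shortest paths that touch a vortex at several scales pass through a few canonical nodes (Section 6).

## 2 Previous work on distance oracles

*Approximate oracles.* Thorup [Tho04] used shortest-path separators for planar graphs, and Abraham and Gavoille [AG06] extended them to undirected minor-free graphs. After [KKS11], linear space with constant query time, for fixed $\epsilon$, was obtained for undirected planar [LW21] and minor-free graphs [CCL+24]. Włodarczyk [Wło26] achieves near-linear preprocessing for undirected minor-free graphs. For digraphs he treats reachability and leaves approximate distances to future work.

*Exact oracles.* Cabello's use of Voronoi diagrams [Cab19] led to a sequence of planar oracles [CDW17, GMWW18, LP21, CGL+23]. The last of these can be built in time $n^{1+o(1)}$ [MP26]. The minor-free oracles [LW24, KZ25] rest on VC-dimension instead.

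| Digraphs | Space | Query time | Reference |
|---|---|---|---|
| Planar | $n\log^{O(1)}n$ | $\sqrt n\log^{O(1)}n$ | [FR06] |
| Planar | $n^{1+o(1)}$ | $\log^{2+o(1)}n$ | [CGL+23] |
| Planar | $n\log^{2+o(1)}n$ | $n^{o(1)}$ | [CGL+23] |
| $K_h$-minor-free | $O(n^{2-1/(4h-1)})$ | $O(\log n)$ | [KZ25] |

*Table 2. Earlier exact oracles for weighted digraphs.*

*Ideas that we use.* The patterns of Section 3 are a form of multiple-source shortest paths [Kle05, CCE13], close to the divide-and-conquer version in [DKPW22]. Lemma 3 is the familiar connectivity of Voronoi cells. Our search uses triangle-inequality lower bounds, as landmark methods do [GH05], and the classical logarithmic bound for dominating sets in tournaments. The two-way branching that it controls also appears in [LP21]. The treatment of clique-sums and apices is standard, and cutting a vortex along embedded paths goes back at least to [AG06].

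## 3 Distances to a wall

### 3.1 Conventions

A word holds $O(\log n)$ bits or a real number. Reals are only added, subtracted, and compared. Lengths are nonnegative; negative lengths without negative cycles can be removed by node potentials.

We view a digraph as an undirected graph whose edges have a length in each direction. A missing direction, or an edge that we add, gets a length larger than the sum of all existing lengths. An answer that large is reported as $\infty$. Embedded graphs are given maximum degree three by splitting nodes with edges of length zero.

We make shortest paths in the graph $G$ under discussion unique by adding infinitesimal multiples of random positive $O(\log n)$-bit integers [MVV87]. Uniqueness is checked during preprocessing, and the infinitesimals are dropped from the answer. Thus two shortest paths that both visit $z$ and later $z'$ agree in between.

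A *candidate* is a number guaranteed to be at least $d(u,v)$. A query algorithm records candidates and returns the least one.

The *dyadic intervals* of a sequence arise by halving it recursively. Those of equal depth form a *level*. Throughout, $g\ge 1$ bounds the Euler genus, and $\tilde O$ hides factors $(g\log n)^{O(1)}$. Every object that we store can be computed from its definition in polynomial time, so we analyze only space and query time.

### 3.2 Walls

Let $G'$ be a connected subgraph of $G$, embedded in a surface. A *wall* is a sequence of nodes of $G'$ of one of two kinds.

- A *path wall* is a path. We cut along it, which doubles its edges and inner nodes and opens a new face. In that face we attach two pendant nodes, called *sites*, for each wall node, one on each side. The sites form two *rows*, both ordered like the wall.
- A *face wall* lies in order around an empty disc. We attach one pendant site to each wall node, giving one row.

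In both cases the sites lie on a circle that bounds an empty disc, the *cap*. Pendant edges have length zero. A query node on a path wall is identified with one of its copies.

The *out-system* of the wall is the resulting graph, with a penalty $M$ added to every arc that leaves a copy of a wall node, except arcs to sites. Here $M$ exceeds the sum of all lengths. Ties between paths are broken by one lexicographic rule on arcs, common to all systems. Let $f_u(i)$ be the distance in the system from $u$ to site $i$. The *tree of $u$* is the union of the paths from $u$ to all sites.

The *in-system* is defined with directions reversed, and $r_v(j)$ is its distance from site $j$ to $v$. Everything below applies to it symmetrically.

The symbol $d$ always denotes distance in $G$, where a site or copy stands for its wall node. Thus $f_u(i)\ge d(u,i)$. Call $i$ *true* for $u$ if equality holds. This means that the shortest path in $G$ from $u$ to that node lies in $G'$, meets the wall only at its end, and arrives on the side of $i$.

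### 3.3 Three topological facts

Consider a simple closed curve made of paths of a system and arcs of the circle, with the arcs pushed slightly into the cap. There are at most $2^g$ homology classes over $\mathbb Z_2$. If the class of the curve is zero, we say that it *bounds*. It then separates the surface, and its *inside* is the side not containing the center of the cap. A site off the curve is inside exactly when it lies along one of the arcs.

**Lemma 1.** *Let $X$ and $Y$ be disjoint connected subgraphs, possibly using arcs of the circle. If sites $i_1<\dots<i_k$ lie alternately in $X$ and $Y$, then $k=O(g)$.*

*Proof.* In the cap, add a node adjacent to $i_p$ and $i_{p+1}$ for each $p<k$, and one more node adjacent to all of these. This gives a $K_{3,k-1}$ minor. By Euler's formula, $K_{3,m}$ embeds only if $m\le 2g+2$. ∎

An interval of a row is *flat* for $u$ if, for every two consecutive sites in it, the path between them in the tree of $u$ bounds together with the arc between them. By adding homology classes, the same then holds for any two sites of the interval.

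**Lemma 2.** *On each level, at most $2g$ dyadic intervals are not flat for $u$.*

*Proof.* Let there be $k\ge2$ sites. Contract the tree of $u$, without its sites, to one node, and join the sites to a new node in the cap. We get two nodes joined by $k$ parallel edges. By Euler's formula, at least $k-g$ faces are discs. Face lengths are even and sum to $2k$. If $p$ discs have length two, then $2p+4(k-g-p)\le 2k$, so $p\ge k-2g$. Each such disc shows that the curve of one consecutive pair of sites bounds. ∎

**Lemma 3.** *For nodes $x,y$ of a system, let $\delta(z)$ be the system distance from $x$ to $z$ minus that from $y$ to $z$. Let $i<k<j$ be sites of an interval that is flat for $y$, and suppose that $\delta(k)<\lambda\le\min(\delta(i),\delta(j))$.*

*Then every node $z$ with $\delta(z)<\lambda$ is strictly inside the curve formed by the arc $[i,j]$ and the $i$-to-$j$ path in the tree of $y$. In particular, $\delta\ge\lambda$ at all sites outside $[i,j]$, in either row.*

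*Proof.* By the triangle inequality, $\delta$ is nondecreasing along shortest paths from $x$ and nonincreasing along shortest paths from $y$. So the nodes with $\delta<\lambda$ induce a connected subgraph. It contains $k$ and avoids the paths from $y$ to $i$ and $j$. ∎

### 3.4 Patterns

For a dyadic interval $I$ of a row, the *pattern of $u$ on $I$* is the last node $s$ common to the paths from $u$ to all sites of $I$. Writing $\ell(u,s)$ for the system distance from $u$ to $s$, we have
$$f_u=\ell(u,s)+f_s\quad\text{on } I.$$
The pattern determines whether $I$ is flat. The *hull* of $s$ is the smallest subinterval of $I$ that contains all sites of $I$ true for $s$.

Given a set of sources, we store every pair $(s,I)$ that occurs as a pattern of a source. With it we store:

- its flatness and its hull;
- a *link* to its pattern on each half of $I$, with the length of the connecting path;
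- an identifier, shared by two patterns on $I$ exactly when their functions differ by a constant on $I$.

Each source has a link to its pattern on each whole row. Following links gives any pattern of $u$, and any value $f_u(i)$, in $O(\log n)$ time. The system's graph is not stored.

**Lemma 4.** *A node is a pattern on $O(g\log n)$ intervals.*

*Proof.* A site is a pattern only on its own singleton. Any other node $s$ is a pattern on $I$ only if its paths to $I$ start with different arcs. Removing one such arc splits the tree of $s$ into two subtrees. By Lemma 1, only $O(g)$ intervals per level meet both, and $s$ has bounded degree. ∎

**Lemma 5.** *Given two flat patterns $s,s'$ on $I$, the minimum of $\delta=f_s-f_{s'}$ on any subinterval of $I$ can be found in $\tilde O(1)$ time.*

*Proof.* Keep a collection of disjoint dyadic intervals, initially a partition of the subinterval into $O(\log n)$ of them. In a round, process each interval as follows. If the two identifiers agree, evaluate $\delta$ once and drop the interval. Otherwise descend into a half with different identifiers for as long as one exists. This finds two sites with different values. Evaluate both and mark the one with the larger value.

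Let $p$ be the best site evaluated so far. Every marked site has value above $\delta(p)$. By Lemma 3, no two marked sites separate $p$, in cyclic order, from a better site. So we keep only the two intervals whose marks are the cyclic neighbors of $p$. We replace them by their halves and clear the marks. There are $O(\log n)$ rounds. ∎

## 4 The search algorithm

Fix an out-system with a set of sources and an in-system with a set of targets, both built on $G'$. For a query $(u,v)$, let $\pi$ be the shortest path in $G$. Let $a$ be its first node on the wall of the out-system, reached at site $i$. Let $b$ be its last node on the wall of the in-system, left at site $j$. We consider two settings.

- **One wall.** The systems have the same wall. The query is *proper* if $\pi$ meets the wall and its parts up to $a$ and from $b$ on lie in $G'$.
- **Two walls.** The systems have disjoint path walls $A$ (out) and $B$ (in), and the query comes with a dyadic interval $I_0$ of sites of $A$. It is *proper* if $\pi$ lies in $G'$, meets both walls but none of their end nodes, and visits $b$ before $a$, and if moreover $i\in I_0$ while the last node of $\pi$ on $A$ has no site in $I_0$.

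**Proposition 6.** *With $\tilde O(1)$ extra words per pattern, a search taking $\tilde O(1)$ time achieves the following for proper queries.*

- *With two walls, it records $d(u,v)$.*
- *With one wall, it records $d(u,v)$ or outputs a list that includes the smallest dyadic interval of the wall containing $a$ and $b$.*

*For all queries, the recorded numbers are candidates.*

### 4.1 Witnesses

A *cell* is a pair $(I,J)$ of dyadic intervals of sites of the out-system and the in-system. With one wall, we require that they cover the same wall nodes. Let $s$ be the pattern of $u$ on $I$, and let $t$ be the pattern of $v$ on $J$.

The query *fits* the cell if:

- it is proper (with $I_0=I$), $i\in I$, and $j\in J$;
- both patterns are flat, and neither interval is a singleton;
- $\pi$ visits $s$, then $a$ and $b$ in some order, and then $t$. These nodes may coincide.

With one wall, the last condition follows from the others. For a fitting query,
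$$d(u,v)=\ell(u,s)+d(s,t)+\ell(t,v),\qquad d(s,t)=f_s(i)+d(i,t)=d(s,j)+r_t(j).\tag{1}$$

Fix a cell. A pair $(s,t)$ is *relevant* if it arises from a fitting query. We fix one such query for each relevant pair. With two walls, call the pair *returning* if its path $\pi$ meets $A$ again after $t$ and first does so at a site of $I$. With one wall, no pair is returning.

Let $d^*(u,t)$ denote $\min_k(f_u(k)+d(k,t))$ with one wall, and the distance in $G'$ with two walls. A relevant pair is *safe* if
$$d^*(u,t)\ge \ell(u,s)+d(s,t)\quad\text{for every source $u$ with pattern $s$ on $I$.}$$

**Lemma 7.** *Let $(s,t)$ and $(s',t)$ be relevant, and both returning or both not. Put*
$$\psi=(f_s-d(s,t))-(f_{s'}-d(s',t)).$$
*If $\psi$ is positive at two sites of the hull of $s'$ and negative at a site between them, then $(s,t)$ is safe.*

*Proof.* Let $u$ have pattern $s$, and put $\mu=\ell(u,s)+d(s,t)$. For $k\in I$,
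$$f_u(k)+d(k,t)=\ell(u,s)+f_s(k)+d(k,t)\ge\mu .$$
For $k\notin I$, Lemma 3 with $x=u$ and $y=s'$ gives $f_u(k)-\mu\ge f_{s'}(k)-d(s',t)$. Since $f_{s'}(k)+d(k,t)\ge d(s',t)$, we again get $f_u(k)+d(k,t)\ge\mu$. This settles the case of one wall.

With two walls, it shows that every $u$-to-$t$ walk in $G'$ that meets $A$ has length at least $\mu$. Suppose that a shorter walk $\omega$ avoids $A$.

If the pairs are returning, continue $\omega$ along the path of $(s,t)$ to its next site $k\in I$. Then
$$f_u(k)<\mu+d(t,k)=\ell(u,s)+d(s,k)\le f_u(k),$$
a contradiction.

Otherwise, consider the curve formed by the hull of $s'$ and the path joining its ends in the tree of $s'$. By Lemma 3, $\psi$ is positive at both ends. A second application, with $\lambda=\mu-d(s',t)$, shows that $t$ is inside the curve, because $\omega$ is shorter than $\mu$.

Let $\pi'$ be the path of $(s',t)$. Follow it from $t$ forward to the next node of $A$, or backward to the last node of $A$ if there is no next one. In either case we reach a site outside $I$.

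This piece of $\pi'$ avoids the curve. Indeed, the shortest path from $s'$ to any of its non-wall nodes passes through $A$. That is not so for non-wall nodes of the curve, because the ends of the hull are true for $s'$. The piece's only wall copy belongs to a site outside $I$, and to no other site, as $\pi'$ avoids the ends of $A$. So a site outside $I$ is inside the curve, a contradiction. ∎

We now define two domination relations. Each is reflexive and relates any two elements in at least one direction. In such a relation some element dominates at least half of the elements, so repeated choice gives a dominating set of size $O(\log n)$.

*The witnesses of $t$.* Consider all $s$ for which $(s,t)$ is relevant and not safe, treating returning and non-returning pairs separately. With $\psi$ as in Lemma 7, say that $s'$ dominates $s$ if, for some half of $I$, we have $\psi\ge0$ on the intersection of that half with the hull of $s$.

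Suppose that neither dominates the other. Then each half contains a negative site in the hull of $s$ and a positive site in the hull of $s'$. This gives the sign sequence $+,-,+$ or $-,+,-$. By Lemma 7, one of the two pairs is safe, a contradiction. The witnesses of $t$ are the members of the two resulting dominating sets.

*The witnesses of $s$.* Consider all $t$ for which $(s,t)$ is safe, and put
$$\chi=(r_t-d(s,t))-(r_{t'}-d(s,t')).$$
Say that $t'$ dominates $t$ if $\chi\ge0$ on a half of $J$, or if $\chi$ is positive at both ends of $J$ and negative somewhere in $J$.

If some half does not contain both strict signs, then one of $t,t'$ dominates the other. Otherwise $\chi$ or $-\chi$ contains $+,-,+$, and by Lemma 3 that function is positive at both ends. So there is a dominating set of size $O(\log n)$. Its members are the witnesses of $s$.

With each witness we store the distance of its relevant pair, the two sites of that pair, and the terms of (1).

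### 4.2 The test

Let the query $(u,v)$, fitting or not, have flat patterns $s,t$ in a cell. The test computes *bids* for the actions "discard a given half" and "split".

- For each witness $s^*$ of $t$, let $\varphi=f_s-f_{s^*}+d(s^*,t)$. For each half of $I$, bid for discarding it the minimum of $\varphi$ on its intersection with the hull of $s$. An empty minimum is $+\infty$. Record $f_u(i^*)+d(i^*,t)+\ell(t,v)$, where $i^*$ is the site in $I$ of the pair $(s^*,t)$.
- For each witness $t^*$ of $s$, let $\varphi=r_t-r_{t^*}+d(s,t^*)$. For each half of $J$, bid for discarding it the minimum of $\varphi$ on it. If the smaller value of $\varphi$ at the two ends of $J$ exceeds $\min_J\varphi$, bid that value for splitting. Record $\ell(u,s)+d(s,j^*)+r_v(j^*)$, where $j^*$ is the site in $J$ of $(s,t^*)$.

The highest bid wins, and ties favor discarding. The *score* of a split bid $L$ is $\ell(u,s)+L+\ell(t,v)$. By Lemma 5, the test takes $\tilde O(1)$ time.

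**Lemma 8.**

*(a) If the query fits the cell and $d(u,v)$ is not recorded, then the winner either discards a half not containing the query's site, or is a split with score greater than $d(u,v)$.*

*(b) If the query is proper and $j\notin J$, every split bid has score at most $d(u,v)$.*

*Proof.* (a) If $(s,t)$ is not safe, a witness of $t$ dominates $s$. If it is safe, a witness of $s$ dominates $t$. So there is a discard bid of at least $d(s,t)$ or a split bid greater than $d(s,t)$.

It remains to show that all bids for discarding the query's own halves are below $d(s,t)$. For a witness $s^*$, equation (1) gives
$$\varphi(i)=d(s,t)-\big(f_{s^*}(i)+d(i,t)-d(s^*,t)\big)\le d(s,t).$$
Equality means that the shortest path from $s^*$ to $t$ first meets the wall at $i$. Then $i^*=i$, and $d(u,v)$ was recorded. So the inequality is strict. As $i$ is true for $s$, it lies in the hull of $s$. The argument for $t^*$ and $j$ is symmetric.

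(b) Let $L$ be a split bid from $t^*$. Lemma 3 in the in-system gives
$$r_v(j)\ge r_{t^*}(j)+L+\ell(t,v)-d(s,t^*).$$
We also have $d(u,j)+r_{t^*}(j)\ge d^*(u,t^*)$. With one wall, this holds because $\pi$ reaches $b$ through $a$. With two walls, it holds because both paths lie in $G'$. Finally, $(s,t^*)$ is safe. Together these give
$$d(u,v)=d(u,j)+r_v(j)\ge \ell(u,s)+L+\ell(t,v).\qquad∎$$

### 4.3 Proof of Proposition 6

A *run* starts with one active cell whose patterns are flat, and proceeds in rounds. Cells with a singleton interval or without bids are dropped. The others are treated as follows.

- If a discard wins, the interval concerned is replaced by its other half.
- Among the cells where a split wins, only one with the largest score is kept. It is replaced by two cells, one for each half of $J$.

With one wall, every halving is applied to both $I$ and $J$.

There are $O(\log n)$ rounds, and the number of active cells grows by at most one per round. The active cells have disjoint intervals $J$. Hence, by Lemma 8, a fitting cell never loses the competition between splits and never discards the query's half, unless $d(u,v)$ has been recorded.

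*One wall.* For each pair of rows, start a run from every maximal dyadic interval on which both patterns are flat. Output all intervals visited and all intervals that are not flat. By Lemma 2, there are $\tilde O(1)$ of them.

Let $K$ be the smallest dyadic interval containing $a$ and $b$. If it is flat in the correct rows, some run starts from an interval containing it. While the current interval strictly contains $K$, both sites lie in the same half, and that half survives. So $K$ is output. Each pattern belongs to at most two cells, which bounds the space.

*Two walls.* Start a run from every pair $(I,J)$ such that $I$ is a maximal flat dyadic subinterval of $I_0$ and $J$ is a maximal flat dyadic interval. Two additions are needed.

First, $s$ might come after $b$ on $\pi$. With each link of the out-system we store the last node of $B$ on its path, if any, and the distance to that node. On following the link, we record the distance from $u$ to that node plus the value of $r_v$ at each of its sites. So $d(u,v)$ is recorded if $s$ passes $b$. We do the same for $t$ and $a$. These cases include singleton intervals. Thus an active cell with $i\in I$ and $j\in J$ fits unless $d(u,v)$ has been recorded.

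Second, a pattern now belongs to too many cells. For a pattern $(s,I)$, color a site $k$ of $B$ with a half of $I$ if the path from $s$ to some true site of that half leaves $B$ for the last time at $k$. A site may get both colors. In a fitting cell, $j$ has the color of the half containing $i$. So if $J$ contains only one color, we replace $I$ by that half without a test. If it contains none, we drop the cell. We proceed symmetrically for $(t,J)$. The witnesses of $s$ are then needed only for intervals $J$ that contain both colors.

There are $O(g)$ such intervals per level. To see this, choose sites of alternating colors from them, and take the final pieces, from $B$ to $A$, of the corresponding paths. These pieces are disjoint, since two shortest paths from $s$ agree up to any common node. Together with the subpaths of $A$ under the two halves of $I$, they form two disjoint connected subgraphs. Lemma 1 applies.

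Each pattern therefore stores its $\tilde O(1)$ two-colored intervals, the colors in their halves, and their witnesses. ∎

## 5 Exact distance oracle for genus $g$ graphs

**Theorem 1.** *An $n$-node digraph embedded in a surface of Euler genus at most $g$, where $g\ge1$, has an exact distance oracle with space $n(g\log n)^{O(1)}$ and query time $(g\log n)^{O(1)}$. It can be built in expected polynomial time.*

### 5.1 Overview

We use the decomposition of [Tho04, KKS11]. For any rooted spanning tree of a connected graph of Euler genus $g$, there are $O(g)$ root paths whose removal leaves a planar graph [Epp03]. In a planar graph, there are two root paths whose removal leaves components with at most two thirds of the nodes [LT79].

We apply these facts recursively, each time to a shortest-path tree of the current component. The recursion has depth $O(\log n)$. At each stage, a shortest path either meets a separator path or lies in one component. It therefore suffices to do the following for a connected embedded graph $G$ and a directed shortest path $P$: using space $\tilde O(n)$ and time $\tilde O(1)$, record $d(u,v)$ whenever $\pi$ meets $P$.

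### 5.2 Preprocessing algorithm

Build both systems for the wall $P$, with all nodes as sources and targets, and prepare the one-wall search. By Lemma 4, this takes space $\tilde O(n)$.

Let $K$ be a dyadic interval of $P$, with earlier half $A$ and later half $B$. Each pattern on $K$ stores its distances to and from the ends of $A$ and $B$.

Let $G_K$ be the component of $G-(P\setminus K)$ that contains $K$. On $G_K$, build the out-system of $A$ and the in-systems of $A$ and $B$. The sources are the nodes of $G_K$ that are patterns on $K$ in the out-system of $P$, and the targets are defined likewise. Prepare the one-wall search for $A$ and the two-wall search for $A,B$.

**Lemma 9.** *These systems have $\tilde O(n)$ patterns in total, over all $K$.*

*Proof.* We treat the out-systems; the in-systems are symmetric. Let $X_K$ consist of the copies of nodes of $K$ and the patterns on $K$, in either row, in the out-system of $P$. Then $\sum_K|X_K|=\tilde O(n)$. By Lemma 4, it suffices to show that $O(g|X_K|)$ other nodes $z$, not counting sites, are patterns in the system on $G_K$.

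At such a node $z$, two paths from a source to sites diverge. Let $y$ be the last node of $K$ before $z$, or the source if there is none. Follow both paths from $y$ through $z$ to their next node of $K$. Each piece is shortest among the paths that avoid $P$ internally and have the same ends and sides. So both pieces lie in the tree of a member $y$ of $X_K$ in the out-system of $P$.

Restrict that tree to the paths to sites of $K$. Since $z\notin X_K$, all paths from $z$ to one row of $K$ start with the same arc. Hence one subtree below $z$ contains only sites of the first row, and the other only sites of the second.

For fixed $y$, no such $z$ is an ancestor of another. If there are $m\ge2$ of them, their subtrees give a $K_{3,m}$ minor together with the rest of the tree and two nodes in the cap, one joined to each row. So $m=O(g)$. ∎

### 5.3 Query algorithm

Whenever an interval or a row is unknown, we try all $\tilde O(1)$ possibilities. Wrong choices still give candidates.

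Run the one-wall search for $P$. Unless $d(u,v)$ is recorded, it supplies the smallest dyadic interval $K$ containing the first and last nodes of $\pi$ on $P$. If $K$ is a singleton, record $f_u(i)+r_v(j)$.

Otherwise let $s,t$ be the patterns on $K$. The subpath of $\pi$ from $s$ to $t$ contains all its visits to $P$. It suffices to find $d(s,t)$ and add $\ell(u,s)+\ell(t,v)$. If $\pi$ visits an end of $A$ or $B$, the stored distances give $d(s,t)$.

Suppose that it does not. If $\pi$ visits a node of $P$ and afterwards a later node of $P$, it follows $P$ in between. Hence its first visit is in $B$ and its last is in $A$. For the same reason it never visits $P\setminus K$ and never goes from $A$ to $B$. In particular, the subpath lies in $G_K$.

Run the one-wall search for $A$ on $(s,t)$. Unless it records $d(s,t)$, it supplies the smallest dyadic interval containing the first and last nodes of $\pi$ on $A$. A singleton is handled as before. Otherwise let $I_0$ be the half containing the first of these nodes, in the correct row. The query $(s,t)$ is now proper for two walls, and the two-wall search records $d(s,t)$. This proves Theorem 1. ∎

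## 6 Exact distance oracle for $H$-minor-free graphs

**Theorem 2.** *There is an absolute constant $c$ such that, for every fixed graph $H$, every $n$-node digraph whose underlying graph is $H$-minor-free has an exact distance oracle with space $O(n\log^c n)$ and query time $O(\log^c n)$. It can be built in expected polynomial time.*

In this section, constant factors may depend on $H$, but exponents of $\log n$ do not.

### 6.1 Reduction to one vortex

We use the structure theorem of Robertson and Seymour [RS03], for which polynomial-time algorithms are known [DHK05, GKR13].

> For every $H$ there is a constant $\kappa$ such that every $H$-minor-free graph has a tree decomposition with adhesion at most $\kappa$ and the following property. After deleting at most $\kappa$ apices, each torso is the union of a graph embedded in a surface of Euler genus at most $\kappa$ and at most $\kappa$ disjoint vortices. A vortex meets the embedded graph in nodes $x_1,\dots,x_m$ that lie in order around its own empty disc. It has a path decomposition $X_1,\dots,X_m$ with $x_p\in X_p$ and $|X_p|\le\kappa$.

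We may assume that no bag contains another, so the bags have total size $O(n)$. Give each torso edge, in each direction, the distance in the input graph. The torso then preserves distances.

Assign to each node a home bag containing it, and take a centroid decomposition of the tree. For each of the $O(\log n)$ centroid bags $X$ above its home, a node stores its distances to and from the adhesion set of $X$ that faces its home. When $X$ is its home, we use the node itself as this set.

For a query, the lowest common centroid bag $X$ lies between the two homes. The shortest path meets $X$, and its first and last nodes in $X$ belong to the two stored sets. So $O(1)$ queries in one torso suffice. Paths through apices are handled by storing all distances within the torso to and from each apex.

It remains to treat a torso without its apices. Replace each vortex node by one copy per bag $X_p$ containing it, and join consecutive copies by edges of length zero. Place each vortex edge within one bag, and list the copies bag by bag around the disc. The copy of $x_p$ in $X_p$ keeps its embedded edges. Merge the discs into one by cutting them out, joining their boundaries with bands, and capping the result. This adds $O(1)$ to the genus. After adding isolated nodes and long edges, and splitting nodes, we reach the following situation.

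> $G$ consists of a connected embedded graph $G_0$ with a face wall $\Omega=(1,\dots,N)$, together with *jump edges*. A jump edge joins nodes of $\Omega$ at most $w$ positions apart. Both $N$ and $w$ are powers of two, $w\le N$, and $g,w=O(1)$.

Theorem 1 handles paths in $G_0$. For the others, build both systems of $\Omega$ on $G_0$, with all nodes as sources and targets. A *hop* is a path of $G_0$ that has both ends, and no other node, in $\Omega$. Its homology class is that of the curve obtained by closing it through the cap.

We will use the following observation.

> **(∗)** Take a bounding curve, and a path of $G$ that avoids the curve's paths and visits $\Omega$ both along and off its arcs. Then the path has a node along an arc, within $w$ positions of that arc's end.

Indeed, a hop cannot change sides, so some jump edge does.

### 6.2 Reduction to queries within the vortex

For a pattern $(s,Z)$ of the out-system, let $\mathrm{Esc}(s,Z)$ consist of $s$, if $s\in Z$, and all $a\in Z$ with the following property: some shortest path from $s$ reaches $a$ within $G_0$, with no node of $\Omega$ in between, and later visits $\Omega\setminus Z$. For a singleton $Z$, let $\mathrm{Esc}(s,Z)=Z$. Define the same sets for the in-system.

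**Lemma 10.** $|\mathrm{Esc}(s,Z)|=O(1)$.

*Proof.* The nodes $a\ne s$ are the leaves of a tree of shortest paths from $s$ in $G_0$. Group them by the homology class of the tree path from a fixed leaf. Within a group $a_1<\dots<a_k$, the tree path from $a_1$ to $a_k$ bounds together with $[a_1,a_k]$.

The continuations from $a_2,\dots,a_{k-1}$ avoid this path and each other, since they lie in different subtrees of the shortest-path tree of $s$. By (∗), there are $O(w)$ of them. ∎

We store these sets and run the one-wall search for $\Omega$. Let $a$ and $b$ be the first and last nodes of $\pi$ in $\Omega$. Unless $d(u,v)$ is recorded, we obtain the smallest dyadic interval containing them. Either $a=b$, or they lie in different halves and each belongs to the set $\mathrm{Esc}$ of the pattern on its half. Since
$$d(u,v)=f_u(a)+d(a,b)+r_v(b),$$
it remains to answer queries between nodes of $\Omega$.

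### 6.3 Hubs

A path *spans* a dyadic interval $I$ if it visits all three *parts* of $I$, namely its two halves and $\Omega\setminus I$.

**Lemma 11.** *Only $O(1)$ pairwise disjoint paths can span $I$.*

*Proof.* Discard the $O(w)$ paths that have a node within $w$ positions of an end of a half. Each remaining path contains a hop between two parts. Group the paths by this pair of parts and by the homology class of the hop.

In a group, take the two hops whose ends in one of the halves are extreme. They bound together with one arc in each of the two parts. Every other path of the group visits one of these arcs and also the third part. By (∗), there are $O(w)$ such paths. ∎

For dyadic $I,I'$, let $\mathrm{Hub}(I,I')$ be the set of nodes $h$ with the following property: on some shortest path, the shortest prefix spanning $I$ ends at $h$, and the remainder, starting at $h$, spans $I'$.

**Lemma 12.** $|\mathrm{Hub}(I,I')|=O(1)$.

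*Proof.* Consider the hubs in one part $Z$ of $I$, and choose a path for each. The hub is the first node of its path in $Z$.

Suppose that two prefixes share a node $z$ and the two remainders share a node $z'$. The paths agree from $z$ to $z'$. Both hubs are the first node of $Z$ on this subpath, so they are equal.

For distinct hubs, therefore, the prefixes are disjoint or the remainders are disjoint. Lemma 11 and Ramsey's theorem bound their number. ∎

For dyadic $D$, let $L(D)$ be the union of $\mathrm{Hub}(I,I')$ over all $I,I'\supsetneq D$. It has size $O(\log^2 N)$ and only grows when $D$ shrinks. Every $x\in\Omega$ stores $d(h,x)$ for all $h\in L(\{x\})$.

The *rings* of $D$ are the siblings of $D$ and of its ancestors. They partition $\Omega\setminus D$. A path that visits three rings spans the parent of the one of middle size. Cutting a path where it first visits a third ring, we obtain:

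> **(∗∗)** A shortest path that visits five rings of $D$ contains a node of $L(D)$.

### 6.4 Finding the hop into an interval

Let $y\in\Omega$, and let $K$ be a ring of $\{y\}$. A node $x$ is an *exit* for $(y,K)$ if some shortest path from $y$ first enters $K$ by a hop from $x$. A dyadic interval $D$ is *open* if it contains an exit $x$ such that the shortest path from $y$ to $x$ visits at most four rings of $D$. The parent of an open interval is open.

**Lemma 13.** *For each $(y,K)$ there are $O(\log^{10}N)$ open intervals.*

*Proof.* It suffices to prove a bound of $O(\log^9N)$ for each level whose intervals have size at least $w$. Choose an exit as in the definition from each open interval of the level, together with its hop. Hops from different exits are disjoint.

Set $y$ aside if it was chosen. Divide the other exits into $O(1)$ groups $x_1<\dots<x_k$, so that within a group the hops are homologous and $[x_1,x_k]$ avoids $K$ and $y$.

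For $p<q<r$, the hops from $x_p$ and $x_r$ bound together with $[x_p,x_r]$ and an arc in $K$. The path from $y$ to $x_q$ avoids $K$. It can touch one of the two hops only by passing through that hop's exit. By (∗), it visits $[x_p,x_p+w]$ or $[x_r-w,x_r]$.

This holds for all $p<q<r$. So the path visits the first window for every $p<q$, or the second window for every $r>q$.

Let $D$ be the interval of $x_q$, and consider the first case. A window meets only the ring of $D$ containing $x_p$ and its right neighbor, which is a ring or $D$ itself. The path visits at most four rings. So $x_1,\dots,x_{q-1}$ lie in at most nine rings of $D$.

The levels of these rings determine $D$: descend from the root, going right at those levels, and otherwise to the leftmost half that contains an exit of the group. This leaves $O(\log^9N)$ possibilities. The second case is symmetric. ∎

For each ring $K$, the node $y$ stores:

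- its distances to the first $w$ and last $w$ nodes of $K$;
- every exit $x$ for which $\{x\}$ is open, with $d(y,x)$;
- every maximal dyadic interval $D$ that is not open and is disjoint from $K$, with $d(y,h)$ for all $h\in L(D)$.

The parent of such a $D$ is open or contains $K$, so this takes $\tilde O(1)$ words. By (∗∗), every exit $x$ that is not stored lies in a stored $D$, and the shortest path from $y$ to $x$ passes through some $h\in L(D)$.

For $h\in L(D)$ and a dyadic $Z$ disjoint from $D$, define $\mathrm{Ex}(h,D,Z)\subseteq D$ as follows.

- If $|Z|=1$, it contains $x$ if the shortest path from $h$ to $Z$ ends with a hop from $x$.
- If $|Z|>1$, it contains $x$ if some shortest path from $h$ first enters the parent of $Z$ by a hop from $x$ to $Z$, and later visits the sibling of $Z$.

**Lemma 14.** *With total space $\tilde O(N)$, a subset of $D$ of size $O(1)$ that contains $\mathrm{Ex}(h,D,Z)$ can be found in $\tilde O(1)$ time.*

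*Proof.* The set has at most one member if $|Z|=1$. Otherwise, the parts of the defining paths from $x$ on are disjoint for different $x$. Indeed, two shortest paths from $h$ agree up to a common node, and that prefix determines $x$. These parts span the parent of $Z$, so Lemma 11 applies.

For fixed $(h,D)$, color a node of $\Omega\setminus D$ with a half of $D$ if its shortest path from $h$ ends with a hop from that half. Hops of different colors are disjoint, and the arc along each half connects the hops of its color. By Lemma 1, $O(1)$ cuts divide $\Omega$ into segments that each contain at most one color.

Store the cuts, the colors, and the set $\mathrm{Ex}(h,D,Z)$ for the $O(\log N)$ intervals $Z$ that straddle a cut. For any other $Z$, the set lies in a known half of $D$. Continue with that half, until a stored set or a singleton is reached. There are $O(N\log^2N)$ pairs $(h,D)$. ∎

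### 6.5 Query algorithm within the vortex

Fix a target $b\in\Omega$. For $y\in\Omega\setminus\{b\}$, let $K(y)$ be the ring of $\{y\}$ that contains $b$. Let $\mathrm{next}(y)$ be the first node of $K(y)$ on the shortest path from $y$ to $b$.

**Lemma 15.** *Given $y$ and $b$, in $\tilde O(1)$ time we can list pairs $(y',\lambda)$ with $\lambda\ge d(y,y')$, among them $\mathrm{next}(y)$ with its exact distance.*

*Proof.* Let $y'=\mathrm{next}(y)$. If $y'$ is entered by a jump edge, it is among the first or last $w$ nodes of $K(y)$, and its distance is stored.

Otherwise it is entered by a hop from an exit $x$. Let $Z$ be $\{b\}$ if $y'=b$, and otherwise the ring of $\{b\}$ that contains $y'$. We try all $O(\log N)$ possibilities. In the second case, the parent of $Z$ lies in $K(y)$ and the sibling of $Z$ contains $b$.

Hence either $x$ is stored with $d(y,x)$, or $x\in\mathrm{Ex}(h,D,Z)$ for a stored $D$ and some $h\in L(D)$ with $d(y,x)=d(y,h)+d(h,x)$. Both terms are stored. Lemma 14 gives $\tilde O(1)$ possibilities for $x$, each with an upper bound on $d(y,x)$ that is exact for the correct choice.

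The hop is the path from $x$ to site $y'$ in the out-system, where it pays one penalty. So it contains the pattern $s$ of $x$ on $Z$, and $y'\in\mathrm{Esc}(s,Z)$. For each possible $x$ and each $y'$ in this set, output the bound for $x$ plus $f_x(y')-M$. The latter is at least $d(x,y')$, with equality for the correct hop. ∎

To find $d(y_0,b)$, let $y_{k+1}=\mathrm{next}(y_k)$ as long as $y_k\ne b$. Three rounds of Lemma 15 give $\tilde O(1)$ nodes with upper bounds on their distances from $y_0$. They include $y_1,y_2,y_3$, as far as these exist, with exact distances. We record the bound of $b$ whenever it is listed. For each listed $h\in L(\{b\})$, we record its bound plus $d(h,b)$.

If $b$ is among $y_0,\dots,y_3$, we are done. Otherwise $y_4$ exists. The intervals $K(y_k)$ are nested, and $y_{k+1}$ is the first node of the whole path in $K(y_k)$.

Let $I$ be the parent of $K(y_1)$. Then $y_0\notin I$, the node $y_1$ lies in one half of $I$, and $y_2$ is the first node in the other half. So the shortest prefix spanning $I$ ends at $y_2$. In the same way, $y_2,y_3,y_4$ show that the remainder spans the parent of $K(y_3)$. Both parents contain $b$, so $y_2\in L(\{b\})$, and $d(y_0,b)$ is recorded.

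All structures together take space $\tilde O(n)$, and a query takes time $\tilde O(1)$. The parameters $g$, $w$, and $\kappa$ entered only through constant factors. This proves Theorem 2. ∎
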